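\documentclass[12pt]{article}
\usepackage{amssymb}
\title{Wadge comparability implies\\ Projective Determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{{\cal T}}
\newcommand{\step}[1]{\bigskip{\it #1}}

\begin{document}

\maketitle
For $A,B\subset\R=\omega^\omega$, write $A\le_W B$ if $A$ is the
preimage of $B$ under a continuous function. This note concerns the
following statement, which we call $(WC)$:

\bigskip
for any two projective sets $A$ and $B$, either $A\le_W B$ or
$B\le_W\R\setminus A$.

\bigskip
By Wadge's lemma, Projective Determinacy implies $(WC)$. The converse is
the projective case of a problem of Solovay, who conjectured that in
$L(\R)$ the comparability of all sets of reals implies $AD$ (see
\cite{And}). Other consequences of determinacy are known to be too weak:
Steel showed that measurability, the Baire property and uniformization
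for the projective sets do not give Projective Determinacy back (see
\cite{Sch,HS,CL}). For $(WC)$, as far as we know, only the first two
levels have been recovered:

\begin{thm}\label{old}
(Harrington \cite{Har}, Hjorth \cite{Hj}) Let $n\in\{1,2\}$. If any two
${\bf\Pi}^1_n$ sets are comparable in the above sense, then
${\bf\Pi}^1_n$ determinacy holds.
\end{thm}

We recover all of them:

\begin{thm}\label{main}
$(ZFC)$ $(WC)$ implies Projective Determinacy.
\end{thm}

Thus Projective Determinacy is equivalent to the determinacy of the Wadge
games for projective sets. Our argument is not level by level, and we do
not settle Solovay's conjecture for $L(\R)$.

The idea has a parallel in Schindler's note \cite{Sch}. There the position of
$\omega_1$ in the core model $K$ is detected by a projective formula, by
means of coiterations. A contradiction results because forcing moves
$\omega_1$ along $K$, while generic absoluteness freezes the formula. We
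freeze such a formula on a Turing cone instead. Getting Woodin cardinals
from core models built on a cone goes back to Woodin (see
\cite[\S7]{CMIP}, \cite{MSW}), who had Turing determinacy available.
From $(WC)$ we only extract Turing determinacy for sets which do not
alternate infinitely often along descending sequences of degrees, in the
spirit of the use of $\omega_1^x$ in \cite{Har}. The point is that
``$\omega_1$ is a successor cardinal in some mouse'' defines such a set.

Our premice are those of \cite{Out}, and $M_0(b)=L(b)$. ``Iterable''
refers to all set-sized trees. Let $(D_n)$ stand for
${\bf\Pi}^1_{n+1}$ determinacy. We shall quote the following results.

\bigskip
(a) (Martin, Harrington, Neeman, Woodin; see \cite{Nee,MSW}.) $(D_n)$
holds if and only if there is an $\omega_1$-iterable $M_n^\#(x)$ for
every real $x$. If there is one for a given $x$, then all
$\Pi^1_{n+1}(x)$ games are determined.

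\bigskip
(b) (Martin; see \cite{KS}.) For even $m>0$, ${\bf\Delta}^1_m$
determinacy implies ${\bf\Pi}^1_m$ determinacy.

\bigskip
(c) (See \cite{PW,MSW}.) Assume $(D_n)$, and let $F(b)=M_n^\#(b)$ for
countable self-wellordered $b$. The graph of $F$ is $\Pi^1_{n+2}$ in the
codes. If $n$ is even, then ``$Q$ is a level of $M_n(b)$ projecting to
$b$'' is $\Sigma^1_{n+2}$ in the codes. Let $N\subset HC$ be a transitive
model of $ZFC$ which is closed under $F$. Then $N$ is $\Sigma^1_{n+2}$
correct, $F\upharpoonright N$ is the $M_n^\#$ operator of $N$, its values
are iterable in $N$, and the set-generic extensions of $N$ are closed
under $F$ as well.

\bigskip
(d) (See \cite{Out,PW}.) Assume $(D_n)$. Let $\T$ be a countable normal
tree of limit length whose common part $M(\T)$ has height $\delta$. A
Q-structure for $\delta$ is a $\delta$-sound extension of $M(\T)$ which
is minimal with respect to projecting strictly below $\delta$ or defining
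a failure of the Woodinness of $\delta$. Let $Q(\T)$ be the level of
$M_n(M(\T))$ which is a Q-structure, if there is one. At most one cofinal
branch $b$ has $Q(\T)\unlhd M^\T_b$, and any iterable $(n+1)$-small
Q-structure equals $Q(\T)$.

For a real $a$, call a sound $a$-premouse $M$ a {\it candidate} if $M$ is
not $(n+1)$-small but its proper levels are. An iteration strategy for a
candidate picks branches as above, with $F(M(\T))$ in place of
$M_n(M(\T))$. So $M$ fails to be $\omega_1$-iterable exactly when a
certain $\Pi^1_{n+2}(M)$ set is nonempty. Its elements, the {\it
refutations} of $M$, code a bad tree together with the relevant values of
$F$. If $N$ is as in (c) and $M\in N$, then $M$ has no refutation in $N$
if and only if $M$ is the iterable $M_{n+1}^\#(a)$ of $N$.

\bigskip
(e) (The $K$ existence dichotomy.) Assume $ZFC$ and that every set has an
iterable $M_n^\#$. Let $a$ be a real with no iterable $M_{n+1}^\#(a)$.
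Then there is a definable, proper class, $(n+1)$-small $a$-premouse $K$
without Woodin cardinals, which is iterable in $V$ and in all set-generic
extensions, and has $\mu^{+K}=\mu^+$ for all singular cardinals $\mu$.
For $n=0$ this is the theorem of Jensen and Steel \cite{JS}. For $n>0$ it
is the standard relativization of that theorem, in which $M_n^\#$
supplies the Q-structures; cf.\ \cite{CMW,CMI} and its use in \cite{MSW}.

\bigskip
{\sc Proof of Theorem \ref{main}.} Assume $(WC)$. We say that
$A\subset\R$ {\it alternates} if there are reals
$x_0\ge_T x_1\ge_T\cdots$ such that $x_k\in A$ exactly for the even $k$.

\step{Claim 1.} A projective Turing invariant set $A$ which does not
alternate either contains a cone or is disjoint from a cone.

\bigskip
Otherwise $A$ and its complement are both cofinal in the degrees. Let
each real $z$ code a partial continuous function $f_z$ in the usual way,
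so that every continuous function has a code and $f_z(x)\le_T z\oplus x$.
For $x=z\oplus w$, put $h(x)=f_z(x)$ if this is defined, and $h(x)=x$ if
not. Then $h$ is Borel and $h(x)\le_T x$. As $A$ does not alternate,
there is a least $k=\ell(x)$ such that $h^k(x)$ and $h^{k+1}(x)$ lie on
the same side of $A$. Consider the projective sets
$$B=\{x\in A:\ell(x)\equiv 0,1\bmod 4\},\qquad
C=\{x\notin A:\ell(x)\equiv 1,2\bmod 4\}.$$
If $x$ and $h(x)$ lie on the same side of $A$ then $\ell(x)=0$, and
otherwise $\ell(x)=\ell(h(x))+1$. It follows that
$$x\in A\ \Rightarrow\ (x\in B\Leftrightarrow h(x)\notin C),\qquad
x\notin A\ \Rightarrow\ (x\in C\Leftrightarrow h(x)\in B).$$
Let $f_z$ be total. By cofinality and invariance, some $z\oplus w$ is in
$A$, and it shows that $f_z$ does not reduce $B$ to $C$. Likewise some
$z\oplus w'$ is outside $A$, and it shows that $f_z$ does not reduce $C$
to $\R\setminus B$. This contradicts $(WC)$, and proves Claim 1.

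\bigskip
We prove $(D_n)$ by induction on $n$. Theorem \ref{old} gives $(D_0)$. So
assume $(D_n)$, let $F$ be as in (c), and fix a real $a$. From now on all
premice are $a$-premice. For $x\in\R$ let
$$N_x=L_{\omega_1}[F,a,x],$$
where $F$ is used as the predicate giving the theory of $F(b)$ with
parameters from $b\cup\{b\}$. Then $N_x$ is closed under $F$, it is
definable over $HC$ uniformly from $a$ and $x$, and $y\le_T x$ implies
$N_y\subset N_x$.

\step{Claim 2.} $N_x$ is a model of $ZFC$ with a weakly inaccessible
cardinal.

\bigskip
Let $S\subset\omega_1$ be projective in the codes. The set
$\{y:\omega_1^y\in S\}$ does not alternate, because $\omega_1^y$ is
monotone in $y$. By Sacks' theorem \cite{Sa}, every countable
$z$-admissible ordinal above $\omega$ has the form $\omega_1^y$ with
$y\ge_T z$. So by Claim 1, $S$ contains a club or is disjoint from one.
By Fodor's lemma, projective regressive functions are then constant on
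clubs.

The regularity of $\omega_1$ gives all axioms in $N_x$ except Power Set.
Suppose that some $\gamma<\omega_1$ has uncountably many subsets in $N_x$,
and list them in order of construction as
$\langle B_\alpha:\alpha<\omega_1\rangle$. For each $\xi<\gamma$ the truth
value of $\xi\in B_\alpha$ is constant on a club. Hence $B_\alpha$ is
constant on a club, which is absurd. So $N_x\models ZFC$, and its limit
cardinals form a club. If all the uncountable ones were singular in
$N_x$, then their cofinalities, and each term of their least cofinal
sequences, would be constant on a club. This is again absurd, and Claim 2
is proved.

\bigskip
In particular, generic filters over $N_z$ exist for all posets in $N_z$.
If $x\ge_T z$ is set-generic over $N_z$, then $N_x=N_z[x]$. Indeed, $N_x$
includes $N_z[x]$, and by (c) the latter model can carry out the
construction of $N_x$.

Call a putative normal tree $\T$ {\it guided} if for every limit
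$\lambda<lh(\T)$, $Q(\T\upharpoonright\lambda)$ exists and is an initial
segment of $M^\T_\lambda$. An {\it obstruction} for a premouse $P$ is a
guided tree $\T$ on $P$ such that either $\T$ has an ill-founded last
model, or else $\T$ has limit length, $Q(\T)$ exists, and no cofinal
branch $b$ has $Q(\T)\unlhd M^\T_b$. By (c), the models $N_x$ recognize
obstructions correctly.

\step{Claim 3.} There is a function $\rho\colon\R\to On$, monotone with
respect to $\le_T$, such that the following hold whenever $y\le_T x$ and
$\rho(y)=\rho(x)$.

(1) If $n$ is odd and $p\in\R\cap N_y$, then any $\Pi^1_{n+2}(p)$ set
which meets $N_x$ also meets $N_y$.

(2) If $P\in HC^{N_y}$ has an obstruction in $HC^{N_x}$, then it has one
in $HC^{N_y}$.

\bigskip
For even $n$ take $\rho=0$. By (c), the codes of obstructions for $P$,
with their Q-structures attached, form a set which is $\Sigma^1_{n+2}$ in
a code for $P$. So (2) holds by the correctness of $N_y$.

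For odd $n$, the first periodicity theorem \cite{Mo} gives a
$\Pi^1_{n+2}$ norm $\varphi$ on a complete $\Pi^1_{n+2}$ set $U$. Put
$$\rho(x)=\sup\{\varphi(r)+1:r\in U\cap N_x\}.$$
The set in (1) has the form $\{w:e(w,p)\in U\}$ with $e$ recursive. If it
meets $N_x$, then there is $r\in U\cap N_y$ such that
$$\exists w\ (e(w,p)\in U\ \wedge\ \varphi(e(w,p))\le\varphi(r)).$$
This statement is $\Sigma^1_{n+2}(p,r)$, so it has a witness in $N_y$.
Thus (1) holds. It implies (2), since the codes of obstructions, with the
relevant values of $F$ attached, form a $\Pi^1_{n+2}$ set. This proves
Claim 3.

\bigskip
Let $\Phi(x)$ say that the following is true in $N_x$:

\bigskip
there is a passive premouse $W$ of height $\omega_1$ such that (i) $W$
has a largest cardinal, whose cofinality in $W$ is not the critical point
of a total extender on the sequence of $W$, and (ii) no
$W|\alpha\prec W$ with $\alpha<\omega_1$ has a countable obstruction.

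\bigskip
The cofinality requirement in (i) is the stability condition of
\cite{JS}. The set $\{x:\Phi(x)\}$ is projective and Turing invariant.

\step{Claim 4.} $\Phi$ has a constant truth value on some cone.

\bigskip
Let $x_0\ge_T x_1\ge_T\cdots$. The ordinals $\rho(x_k)$ and
$\omega_1^{N_{x_k}}$ are non-increasing in $k$, so they are constant from
some point on. From that point on, by Claim 3 (2), any witness for
$\Phi(x_{k+1})$ is also a witness for $\Phi(x_k)$. Hence $\{x:\Phi(x)\}$
does not alternate, and Claim 1 applies.

\bigskip
For the next two claims, let $z$ be a real such that $N=N_z$ has no
iterable $M_{n+1}^\#(a)$. Let $K$ be given by (e) inside $N$.

\step{Claim 5.} There is $x\ge_T z$ such that $\Phi(x)$ holds.

\bigskip
Let $\mu=\aleph_\omega^N$, so that $\mu^{+K}=\mu^{+N}$, and let
$\nu={\rm cf}^K(\mu)$. If $\nu<\mu$ and $\nu$ is measurable in $K$, let
$i\colon K\to K'$ be the ultrapower by the order zero measure on $\nu$.
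Otherwise let $K'=K$. In the first case $i[\mu]$ is a cofinal subset of
$\mu$, and in $K'$ the cofinality of $\mu$ is $\nu$, which is no longer
measurable. Moreover, any wellorder $B\in K$ of $\mu$ embeds into the
restriction of $i(B)$ to $\mu$. So in both cases $\mu^{+K'}=\mu^{+N}$,
and $W=K'|\mu^{+N}$ satisfies (i).

Let $g$ be $Col(\omega,\mu)$-generic over $N$, and let $x$ be the join of
$z$ with a real coding $g$. Then $N_x=N[g]$, and $W$ has height
$\omega_1^{N_x}$. Each $W|\alpha\prec W$ is iterable in $N_x$ and
$(n+1)$-small, and it has a largest cardinal and no Woodin cardinal.
Therefore the branches chosen by its strategy always have Q-structures.
By (d), every guided tree on it follows the strategy and is not an
obstruction. Thus (ii) holds, and Claim 5 is proved.

\step{Claim 6.} There is $x\ge_T z$ such that $\Phi(x)$ fails.

\bigskip
Let $\kappa$ be the least weakly inaccessible cardinal of $N$. We first
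make $\kappa$ the $\omega_1$ of a real, following Jensen and Solovay
\cite{JSo}. After forcing with $Col(\omega,<\kappa)$, choose
$B\subset\kappa$ such that $B\cap[\gamma,\gamma+\omega)$ codes a
wellorder of type $\gamma^{+N}$ for every infinite $N$-cardinal
$\gamma<\kappa$. The uncountable limit cardinals of $N$ below $\kappa$
are singular in $N$. So by induction each $\xi<\kappa$ is countable in
$N[B\cap\xi]$. Let $r_\xi$ be the least real of $N[B\cap\xi]$ which
differs from all $r_\eta$, $\eta<\xi$. By c.c.c.\ almost disjoint forcing
relative to the $r_\xi$, add a real $y$ which codes $B$. Then $B$ can be
decoded recursively in $N[y]$. Putting $x=z\oplus y$, we get
$\omega_1^{N_x}=\kappa$. Also $N_x=N[x]$, being an intermediate model,
has the form $N[G]$ with $G$ generic for a $\kappa$-c.c.\ poset.

Suppose that $W$ witnesses $\Phi(x)$, and work in $N_x$. Then $W$ has no
obstruction of any length. For let $\T$ be one, and collapse a countable
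elementary submodel containing $W$ and $\T$ to a transitive $\bar H$. We
get a tree $\bar\T$ on some $W|\alpha\prec W$. The collapsed
Q-structures are iterable, hence correct, so $\bar\T$ is guided. By (ii),
$\bar\T$ has limit length and has a cofinal branch $b$ with
$Q(\bar\T)\unlhd M^{\bar\T}_b$. As $b$ is unique, $\Sigma^1_1$
absoluteness and the homogeneity of the collapse forcing give
$b\in\bar H$. By elementarity, $\T$ is not an obstruction after all.

Now coiterate $W$ with $K|\kappa^{+K}$, removing only the disagreements
below $\kappa$. At a limit stage, the current model on the $K$ side has a
Q-structure for the common part, because $K$ has no Woodin cardinals. By
(d) this is $Q(\T)$, so a guided tree on the $W$ side can always be
continued. The coiteration thus stops by stage $\kappa$. Since a dropping
branch ends in an unsound model, the usual argument shows that the two
last models have a common initial segment $R$ of height $\kappa$.

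At countable stages, no ordinal below $\kappa$ is sent to $\kappa$ or
beyond. On the $K$ side this is because $\kappa$ is a limit cardinal of
$K$. On the $W$ side it is because, by (i), the non-dropping ultrapower
maps are continuous at the largest cardinal.

Say that a side {\it overflows} if its main branch drops, or sends some
ordinal below $\kappa$ to an ordinal $\ge\kappa$. If a side overflows,
then the coiteration has length $\kappa+1$, and on that side we have:

\bigskip
$(*)$ for club many $\alpha<\kappa$, the branch embedding
$i_{\alpha\kappa}$ has critical point $\alpha$ and sends it to $\kappa$.

\bigskip
By the termination argument of the comparison lemma, $(*)$ cannot hold on
both sides. If the $K$ side overflows, then $R$ has no largest cardinal,
by $(*)$. If it does not, then $R$ is an elementary image of $K|\kappa$,
and again has no largest cardinal. Since $W$ does have one, the $W$ side
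must overflow. So the $K$ side does not, and it gives an elementary
$j\colon K|\kappa\to R$. Write $W_\gamma$ and $i_{\gamma\delta}$ for the
models and embeddings on the $W$ side.

In $N$, take $X\prec H_\theta$ for a large regular $\theta$, containing
the poset and a name for the coiteration, such that $\alpha=X\cap\kappa$
is a singular cardinal and $|X|=\alpha$. The union of a suitable
$\omega$-chain of submodels will do, as $\kappa$ is weakly inaccessible.
By the $\kappa$-c.c., the elementary submodel $X[G]$ has the same
ordinals as $X$. So its transitive collapse $\bar X$ has height less than
$\alpha^{+N}$, and $\alpha$ is as in $(*)$.

We check that ${\cal P}(\alpha)\cap R\subset\bar X$. Let
$A\in{\cal P}(\alpha)\cap R={\cal P}(\alpha)\cap W_\alpha$. For large
enough $\gamma<\alpha$ on the main branch, $\alpha=i_{\gamma\alpha}(\xi)$
and $A=i_{\gamma\alpha}(A')$ for some $\xi<\alpha$ and $A'\subset\xi$.
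The set ${\cal P}(\xi)\cap W_\gamma$ belongs to $X[G]$. It injects into
${\cal P}(\alpha)\cap R$, which is countable because $R$ has no largest
cardinal. Hence $A'\in X[G]$, and so $i_{\gamma\kappa}(A')\in X[G]$. The
collapse of this last set is $i_{\gamma\kappa}(A')\cap\alpha=A$, as
desired. It follows that
$$\alpha^{+R}<\alpha^{+N}.$$
On the other hand $j\in X[G]$, so $j[\alpha]\subset\alpha$. Any wellorder
$A\in K$ of $\alpha$ therefore embeds into the restriction of $j(A)$ to
$\alpha$, and this restriction belongs to $R$. By (e),
$$\alpha^{+R}\ge\alpha^{+K}=\alpha^{+N}.$$
The two inequalities are incompatible, and Claim 6 is proved.

\bigskip
By Claims 4, 5 and 6, the reals $z$ for which $N_z$ has no iterable
$M_{n+1}^\#(a)$ are not cofinal in the degrees. So there is $z_0$ such
that for every $z\ge_T z_0$, $N_z$ has an iterable $M_{n+1}^\#(a)$, which
we denote by $M^z$. Its iterability may a priori fail in $V$. To derive
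$(D_{n+1})$ we distinguish two cases.

\step{Case 1.} $n$ is even.

\bigskip
Let $A$ be $\Delta^1_{n+2}(a)$. By correctness, its two definitions both
define $A\cap N_{z_0}$ in $N_{z_0}$. By (a), applied inside $N_{z_0}$,
one player has a winning strategy there for the game with this payoff.
For either player, being a winning strategy is a $\Pi^1_{n+2}(a)$
property, so the strategy is also winning in $V$. Since $a$ was
arbitrary, ${\bf\Delta}^1_{n+2}$ determinacy holds, and (b) gives
$(D_{n+1})$.

\step{Case 2.} $n$ is odd.

\bigskip
Suppose that $z_0\le_T y\le_T x$ and $\rho(y)=\rho(x)$. As $M^y$ has no
refutation in $N_y$, it has none in $N_x$, by Claim 3 (1). So $M^y=M^x$
by (d). Identify each $M^x$ with the subset of $\omega$ coding its
theory. Since $\rho$ is eventually constant along any descending sequence
of degrees, none of the projective Turing invariant sets
$$\{x:k\in M^{x\oplus z_0}\},\qquad k<\omega,$$
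alternates. By Claim 1, $M^x$ takes a constant value $M$ on a cone. Any
refutation of $M$ would belong to $N_x$ for some $x$ in that cone, which
is impossible. So $M$ is an $\omega_1$-iterable $M_{n+1}^\#(a)$. Since
$a$ was arbitrary, (a) gives $(D_{n+1})$.

\bigskip
\hfill $\square$

\begin{thebibliography}{99}
\bibitem{And} Andretta, Alessandro, {\it Equivalence between Wadge and
Lipschitz determinacy}, Ann. Pure Appl. Logic 123 (2003).
\bibitem{CL} Caicedo, Andr\'es, and L\"owe, Benedikt, {\it The fourteen
Victoria Delfino problems and their status in the year 2019}.
\bibitem{Har} Harrington, Leo, {\it Analytic determinacy and $0^\#$},
J. Symbolic Logic 43 (1978).
\bibitem{HS} Hauser, Kai, and Schindler, Ralf, {\it Projective
uniformization revisited}, Ann. Pure Appl. Logic 103 (2000).
\bibitem{Hj} Hjorth, Greg, {\it $\Pi^1_2$ Wadge degrees}, Ann. Pure Appl.
Logic 77 (1996).
\bibitem{JSo} Jensen, Ronald, and Solovay, Robert, {\it Some applications
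of almost disjoint sets}, in: Mathematical Logic and Foundations of Set
Theory (1970).
\bibitem{JS} Jensen, Ronald, and Steel, John, {\it $K$ without the
measurable}, J. Symbolic Logic 78 (2013).
\bibitem{KS} Kechris, Alexander, and Solovay, Robert, {\it On the
relative consistency strength of determinacy hypotheses}, Trans. Amer.
Math. Soc. 290 (1985).
\bibitem{Mo} Moschovakis, Yiannis, {\it Descriptive set theory}.
\bibitem{MSW} M\"uller, Sandra, Schindler, Ralf, and Woodin, Hugh,
{\it Mice with finitely many Woodin cardinals from optimal determinacy
hypotheses}, J. Math. Logic 20 (2020).
\bibitem{Nee} Neeman, Itay, {\it Optimal proofs of determinacy}, Bull.
Symbolic Logic 1 (1995).
\bibitem{Sa} Sacks, Gerald, {\it Countable admissible ordinals and
hyperdegrees}, Adv. Math. 20 (1976).
\bibitem{Sch} Schindler, Ralf, {\it The consistency strength of
projective uniformization, revisited}, arXiv:math/9710201.
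\bibitem{CMI} Schindler, Ralf, and Steel, John, {\it The core model
induction}, book manuscript.
\bibitem{PW} Steel, John, {\it Projectively well-ordered inner models},
Ann. Pure Appl. Logic 74 (1995).
\bibitem{CMIP} Steel, John, {\it The core model iterability problem},
Lecture Notes in Logic 8 (1996).
\bibitem{CMW} Steel, John, {\it Core models with more Woodin cardinals},
J. Symbolic Logic 67 (2002).
\bibitem{Out} Steel, John, {\it An outline of inner model theory}, in:
Handbook of Set Theory (2010).
\end{thebibliography}
\end{document}
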